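# Identifying Dynamic Demand from Market-Level Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demand for durable goods, storable goods, and subscriptions is often estimated from market shares, using models in which heterogeneous consumers look ahead and prices respond to unobserved demand shocks. We study the nonparametric identification of these models under rational expectations and a common discount factor. We show that the process of market shares determines the process of mean utilities, whatever the persistent heterogeneity and unobserved individual states. Moreover, mean utilities are functions of shares, prices, and iterated forecasts of both. Consequently, if consumers forecast the data no better than the researcher, a completeness condition identifies the demand shocks without a model of supply. Finally, with a finite horizon, the response of sales to news point identifies the discount factor. In the random coefficients logit model of durable goods adoption, all primitives are then identified.

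## 1 Introduction

The effects of a temporary subsidy or price cut depend on who buys, who waits, and how much those who wait care about the future. Researchers commonly infer these things from market-level data, with dynamic versions of the model of Berry, Levinsohn, and Pakes (1995). Examples are Gowrisankaran and Rysman (2012), Melnikov (2013), Lee (2013), Shcherbakov (2016), and De Groote and Verboven (2019). For the static model, Berry and Haile (2014) showed that instruments identify demand without functional form assumptions. To our knowledge, there is no such result for forward-looking consumers with persistent unobserved heterogeneity. Even its first step, the inversion of market shares, is not known to have a unique solution (Fukasawa, 2024, Section 4.2).

In this paper, we provide both the inversion and the identification result. The model, given in Section 2, lets payoffs depend freely on past choices, prices, and serially correlated private tastes. The distribution of tastes and the discount factor are unknown, and prices are endogenous.

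In Section 3, we first prove that market shares can be inverted, with a finite or an infinite horizon. We then show that mean utilities depend on consumers' beliefs only through their forecasts of shares and prices. If consumers cannot forecast the data better than the researcher, these forecasts are known, and they can be treated as additional endogenous regressors. The usual completeness condition then identifies the demand shocks.

We subsequently turn to the discount factor. Comparing markets that have the same past and the same current prices, but different news, gives an equation that is linear in the discount factor and involves no other unknown. It uses the last two periods and allows future prices to be random and to respond to current sales. For the random coefficients logit model of adoption, we go on to identify the distribution of tastes. We verify all our assumptions in an example with endogenous prices and serially correlated demand shocks. Under a restriction on prices, we also obtain a discrete identified set with an infinite horizon. Section 4 gives testable implications and shows that the discount factor is not identified without news.

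Our main contribution is to obtain these results without observing any consumer's type, state, or choice probabilities. Chou, Derdenger, and Kumar (2019) identified a durable goods model and its discount factor from market shares, with logit shocks and no persistent heterogeneity. Chou and Derdenger (2025) added such heterogeneity by using the shares of several consumer segments in each market. Kalouptsidi, Scott, and Souza-Rodrigues (2021) allowed for more general information than we do, but needed choice probabilities conditional on individual states, a known shock distribution, and finite dependence. Kasahara and Shimotsu (2009), Hu and Shum (2012), and Berry and Compiani (2023) used data on individual agents. Sun and Ishihara (2019) showed that a dampened dynamic inversion is a contraction under additional conditions.

Several of our tools are borrowed. The use of a convex surplus function (McFadden, 1981) to invert choice probabilities appears in Chiong, Galichon, and Shum (2016) and Li (2018), and Allen (2022) studied inversion under the law of demand. Shi, Shum, and Song (2018) used cyclic monotonicity (Rockafellar, 1970) for identification. Yao et al. (2012) and Bajari et al. (2016) used a terminal period to learn about discounting. Abbring and Daljord (2020) turned exclusion restrictions into equations in the discount factor alone, in a model with observed states and known shocks. Our Theorem 4 uses their argument that such an equation is analytic and therefore has isolated solutions.

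## 2 Model

Consider a population of markets with $J$ products and periods $t=1,\ldots,T$, where $T\le\infty$. A superscript $t$ denotes a history through $t$. Consumers' information about their market is a filtration $\mathcal F=(\mathcal F_t)$. All filtrations are completed, and equalities between random variables hold almost surely.

Two market processes are adapted to $\mathcal F$. The first is the vector of mean utilities, or *indices*,
$$\delta_t=x_t+\xi_t\in\mathbb R^J,$$
where $x_t$ is observed and integrable and $\xi_t$ is an unobserved demand shock. The second is an observed vector $p_t$, which we call prices but which may include other product characteristics. We do not restrict how $p_t$ is set.

Each market has a continuum of consumers. A consumer privately observes tastes $\theta_t$ and shocks $\varepsilon_t\in\mathbb R^{J+1}$, which are independent of the market. The process $\theta$ has an arbitrary unknown distribution and may contain permanent types. Given $\theta$, the $\varepsilon_t$ are independent over time, with unknown, everywhere positive densities that depend only on $\theta^t$.

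In period $t$, the consumer chooses $d_t$ from a set $D_t(d^{t-1})\subseteq\{0,\ldots,J\}$. The outside option $0$ is always available, and all options are available to those who have only chosen $0$ so far. With $\delta_{0t}=0$, her payoff is
$$\delta_{d_tt}+u_t(d^t,p^t,\theta^t)+\varepsilon_{d_tt},\tag{1}$$
where $u_t$ is unknown. She has rational expectations and discounts with a common factor $\beta>0$, with $\beta<1$ if $T=\infty$. Writing $\|\cdot\|$ for the maximum norm, we assume that
$$\mathbb E\sum_t\beta^{t-1}\Big(\|\delta_t\|+\max_{d^t}|u_t(d^t,p^t,\theta^t)|+\|\varepsilon_t\|\Big)<\infty.\tag{2}$$

One-time adoption is the case in which only $0$ is available after a purchase. Switching costs make $u_t$ depend on $d_{t-1}$. Inventories are covered when they are determined by past purchases and private consumption needs. A positive, permanent, consumer-specific coefficient on $\delta$ can be removed by rescaling that consumer's payoffs.

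For a feasible history $h$ of $t-1$ choices, values satisfy
$$\begin{aligned}
v_{jt}(h)&=\delta_{jt}+u_t((h,j),p^t,\theta^t)+\beta\,\mathbb E[V_{t+1}(h,j)\mid\mathcal F_t,\theta^t],\\
V_t(h)&=\max_{j\in D_t(h)}\{v_{jt}(h)+\varepsilon_{jt}\},
\end{aligned}\tag{3}$$
with $V_{T+1}=0$. If $T=\infty$, they are the $L^1$ limits of finite-horizon values. Because $\beta^{t-1}\mathbb E\max_h|V_t(h)|$ is bounded by the tail of the series in (2), it tends to zero.

Let $W=\mathbb EV_1$. Substituting (3) in (1) and telescoping shows that a feasible plan $d$ has expected discounted payoff
$$W-\mathbb E\sum_t\beta^{t-1}\big[V_t(d^{t-1})-v_{d_tt}(d^{t-1})-\varepsilon_{d_tt}\big].\tag{4}$$
So a plan is optimal if and only if it attains the maximum in (3) in every period. Ties have probability zero. Market shares, as fractions of all consumers, are $s_{jt}=\Pr(d_t=j\mid\mathcal F_t)$ for $j=1,\ldots,J$ under the optimal plan.

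Suppose that we know the joint distribution across markets of the paths of $s_t$, $p_t$, $x_t$, instruments $Z_t$, and any other observed market variables. A feature of the model is identified if it is the same in all specifications that satisfy the stated assumptions and generate this distribution.

## 3 Identification

### 3.1 Berry and Haile's result

If $T=1$, shares are a function of $(\delta,p)$. This function can be inverted, so that $\delta=\mathcal D(s,p)$ for some unknown $\mathcal D$ (Berry, 1994; Berry, Gandhi, and Haile, 2013). If $\mathbb E[\xi\mid Z]=0$, then $\mathbb E[\mathcal D(s,p)\mid Z]=\mathbb E[x\mid Z]$. Berry and Haile (2014) noted that this determines $\mathcal D$, and hence $\xi$, under the completeness condition of Newey and Powell (2003).

Two problems arise if $T>1$. First, the inversion rests on products being substitutes, whereas switching costs make purchases at different dates complements. Second, current shares depend on beliefs about future indices and prices. The indices are unobserved, and beliefs about them generally depend on $x$, $\xi$, and $Z$ separately. It is then unclear what is excluded from inverse demand.

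### 3.2 Inverting market shares

Fix preferences, $\mathcal F$, and $p$. For any adapted index process $\delta$ that satisfies (2), write $W(\delta)$ and $s(\delta)$ for the implied welfare and share process. Define
$$\langle s,\delta\rangle=\mathbb E\sum_t\beta^{t-1}s_t\cdot\delta_t.$$
An intertemporal law of demand solves the first problem.

**Lemma 1.** For any two index processes,
$$W(\delta')\ge W(\delta)+\langle s(\delta),\delta'-\delta\rangle,\tag{5}$$
with equality only if $\delta'=\delta$. Consequently, $\langle s(\delta')-s(\delta),\delta'-\delta\rangle>0$ unless $\delta'=\delta$.

*Proof.* Let $d$ be optimal under $\delta$. Its payoff under $\delta'$ is the right side of (5), which gives the inequality.

Suppose that equality holds, so that $d$ is also optimal under $\delta'$. Mark values under $\delta'$ with a prime. Condition on the entire market process and on $\theta$, and fix a feasible history $h$ of length $t-1$. The event $d^{t-1}=h$ has positive probability and is independent of $\varepsilon_t$, which has a positive density. By (4), $v_{jt}(h)+\varepsilon_j$ and $v'_{jt}(h)+\varepsilon_j$ therefore have the same maximizer in $D_t(h)$ for Lebesgue almost all $\varepsilon$.

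It follows that $v_{jt}(h)-v'_{jt}(h)$ does not depend on $j\in D_t(h)$. Otherwise two options would be ranked in opposite ways, and above all others, on an open set of $\varepsilon$. Call the common difference $\Delta_t(h)$, and note that it equals $V_t(h)-V'_t(h)$. Then (3) gives
$$\Delta_t(h)=\delta_{jt}-\delta'_{jt}+\beta\,\mathbb E[\Delta_{t+1}(h,j)\mid\mathcal F_t,\theta^t],\qquad j\in D_t(h).\tag{6}$$
Iterating (6) with $j=0$ yields $\mathbb E|\Delta_t(h)|\le\beta^k\mathbb E|\Delta_{t+k}(h,0,\ldots,0)|$. The bound is zero at $t+k=T+1$ if $T$ is finite, and tends to zero otherwise. So $\Delta_t(h)=0$ for all $t$ and $h$. Now (6) with $h=(0,\ldots,0)$ gives $\delta_t=\delta'_t$.

The last claim follows by adding (5) to the same inequality with $\delta$ and $\delta'$ interchanged. ∎

For the second problem, we ask how much of the consumers' information is needed to forecast shares and prices. Call a subfiltration $\mathcal H$ of $\mathcal F$ *autonomous* if
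$$\mathbb E[Y\mid\mathcal F_t]\ \text{is }\mathcal H_t\text{-measurable for all }t\text{ and all bounded }\mathcal H_{t+1}\text{-measurable }Y.\tag{7}$$
This is the immersion property of Brémaud and Yor (1978), a form of Granger noncausality. Call $\mathcal H$ *sufficient* if it is autonomous and $(s,p)$ is adapted to it. Clearly, $\mathcal F$ is sufficient, and so is any intersection of sufficient filtrations. There is therefore a smallest sufficient filtration, $\mathcal G$.

If $T$ is finite, $\mathcal G$ consists of iterated forecasts, as in Hoover and Keisler (1984). Let $R_T=(s_T,p_T)$, and let $R_t$ consist of $s_t$, $p_t$, and the conditional distribution of $R_{t+1}$ given $\mathcal F_t$. The filtration generated by $R$ is sufficient. By backward induction, $R$ is adapted to every sufficient filtration. Thus, $\mathcal G_t=\sigma(R^t)$.

**Lemma 2.** If $(\delta,p)$ is adapted to an autonomous filtration $\mathcal H$, then period-$t$ values and choices depend on the market only through $\mathcal H_t$. In particular, $s(\delta)$ is adapted to $\mathcal H$.

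*Proof.* Let $Y$ be an integrable function of $\mathcal H_{t+1}$-measurable and private variables. Then $\mathbb E[Y\mid\mathcal F_t,\theta^t]=\mathbb E[Y\mid\mathcal H_t,\theta^t]$. For a product of a bounded market variable and a bounded private variable, this follows from independence and (7). A monotone class argument gives the general case. Backward induction in (3) now shows that $v_{jt}(h)$ is measurable with respect to $\mathcal H_t$ and $\theta^t$. This is preserved in the limit if $T=\infty$. Choices maximize $v_{jt}+\varepsilon_{jt}$, and shares integrate out the private variables. ∎

**Theorem 1.**

(i) For given preferences, information, and prices, at most one index process generates a given share process.

(ii) The index $\delta_t$ is $\mathcal G_t$-measurable for all $t$.

*Proof.* Part (i) is immediate from Lemma 1. For (ii), let $\bar\delta_t=\mathbb E[\delta_t\mid\mathcal G_t]$. This index process satisfies (2) by Jensen's inequality. The shares $s(\delta)$ are adapted to $\mathcal G$ by definition, and the shares $s(\bar\delta)$ are adapted to $\mathcal G$ by Lemma 2. Because shares are bounded and $\mathbb E[\delta_t-\bar\delta_t\mid\mathcal G_t]=0$,
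$$\langle s(\delta)-s(\bar\delta),\delta-\bar\delta\rangle=0.$$
By Lemma 1, $\delta=\bar\delta$. ∎

Part (ii) is the dynamic counterpart of $\delta=\mathcal D(s,p)$. Inverse demand depends on shares, prices, and their forecasts. Given these, $x$ and the instruments are excluded from it, however they affect consumers' beliefs.

### 3.3 The demand shocks

Let $\mathcal O$ be a filtration specified by the researcher. Each $\mathcal O_t$ is generated by a finite-dimensional vector $o_t$ of observed variables that consumers know at $t$, including $(s^t,p^t)$. It may contain later data if consumers foresee them. We take $\mathcal O_0$ to be trivial.

**Assumption 1.** $\mathcal O$ is autonomous.

**Assumption 2.** For all $t$:

(a) $\mathbb E[\xi_t\mid Z_t]=0$.

(b) If $Y$ is integrable and $\mathcal G_t$-measurable and $\mathbb E[Y\mid Z_t]=0$, then $Y=0$.

Assumption 1 says that consumers cannot forecast the data better than someone who observes $o_t$. It allows for serially correlated demand shocks. Assumption 2 is Berry and Haile's, with forecasts added to the endogenous variables.

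**Theorem 2.** Under Assumptions 1 and 2, $\delta_t$ and $\xi_t$ are identified functions of the data, for all $t$.

*Proof.* By Assumption 1, $\mathcal O$ is sufficient, so $\mathcal G\subseteq\mathcal O$. It also gives $\mathbb E[Y\mid\mathcal F_t]=\mathbb E[Y\mid\mathcal O_t]$ for bounded $\mathcal O_{t+1}$-measurable $Y$. Hence, $\mathcal G$ is the smallest subfiltration of $\mathcal O$ to which $(s,p)$ is adapted and that satisfies (7) with $\mathcal O_t$ in place of $\mathcal F_t$. This description involves only the distribution of the data.

By Theorem 1 and Assumption 2(a), $\delta_t$ is an integrable, $\mathcal G_t$-measurable solution of
$$\mathbb E[\delta_t\mid Z_t]=\mathbb E[x_t\mid Z_t].\tag{8}$$
By Assumption 2(b), there is only one such solution. Finally, $\xi_t=x_t$ subtracted from $\delta_t$; that is, $\xi_t=\delta_t-x_t$. ∎

Theorem 2 identifies shares as a function of indices, prices, and beliefs about them, on their support. It does not require knowledge of $\beta$.

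Assumption 2(b) calls for instruments that move forecasts separately from current payoffs. If forecasts were to reveal $x_t$, then $\xi_t$ would be $\mathcal G_t$-measurable, and the assumption would fail unless $\xi_t=0$. The next lemma gives a sufficient condition. In it, one can think of $m_t$ as the current and forecast indices and costs, of $a_t$ as the part due to observed shifters and announcements, and of $e_t$ as the part due to unobserved shocks.

**Lemma 3.** Let $m_t=a_t+e_t$ be finite-dimensional and adapted to $\mathcal F$. Suppose that, for all $t$:

(a) $(\delta_t,p_t)$ is a function of $m^t$, and the distribution of $m_{t+1}$ given $\mathcal F_t$ depends only on $m^t$.

(b) $Z_t=a^t$ has a Lebesgue density, and $e^t$ is independent of $a^t$ and Gaussian with mean zero, possibly degenerate.

Then Assumption 2(b) holds.

*Proof.* By (a), the filtration generated by $m$ is autonomous. By Lemma 2, it is sufficient. So any $\mathcal G_t$-measurable $Y$ equals $g(m^t)$ for some $g$.

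What remains is the standard completeness argument for exponential families. The case $e^t=0$ is trivial. Otherwise, write $e^t=\Lambda z$, with $z$ standard normal and $\Lambda$ of full column rank. Write $a^t=a_\perp+\Lambda b$, with $a_\perp$ orthogonal to the columns of $\Lambda$. For almost every $a_\perp$, $b$ has a conditional density. So, if $Y$ is integrable and $\mathbb E[Y\mid a^t]=0$, then
$$\int g(a_\perp+\Lambda y)\,e^{-y\cdot y/2}\,e^{b\cdot y}\,dy$$
converges absolutely and vanishes for $b$ in a set of positive Lebesgue measure. Its domain of absolute convergence is convex, and it is real analytic on the interior of that domain. It therefore vanishes on this interior. By uniqueness of Laplace transforms, $g(a_\perp+\Lambda y)=0$ for almost all $y$. Hence, $Y=0$. ∎

The lemma does not need instruments with large support. It allows any form of conduct under which prices are functions of $m^t$.

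### 3.4 The discount factor

We identify $\beta$ from the fact that changes in welfare along a closed path of markets sum to zero. Let $n$ be a finite-dimensional function of the data and $\pi$ a function of $n$. For a given value of $\pi$, a *loop* is a closed curve $n(\lambda)$, $\lambda\in[0,1]$, in a relatively open subset $N$ of the conditional support of $n$. Call a function $\Gamma(n,n')$ *regular* along the loop if it is continuous on $N\times N$ and $\partial\Gamma(n(\lambda),n(\lambda'))/\partial\lambda'$ exists and is continuous on $[0,1]^2$. In that case, define
$$\oint\Gamma=\int_0^1\frac{\partial}{\partial\lambda'}\Gamma(n(\lambda),n(\lambda'))\Big|_{\lambda'=\lambda}\,d\lambda .$$
Regularity conditions below refer to fixed versions of functions that are defined almost everywhere.

**Lemma 4.** Suppose that $\Gamma$ is regular and that, for some real function $W$,
$$W(n')-W(n)\ge\Gamma(n,n')-\Gamma(n,n)$$
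for all $n$ and $n'$ in a set of conditional probability one. Then $\oint\Gamma=0$.

*Proof.* For any cycle $n_0,\ldots,n_k=n_0$ in this set, summing gives
$$\sum_{i=0}^{k-1}\big[\Gamma(n_i,n_{i+1})-\Gamma(n_i,n_i)\big]\le0.\tag{9}$$
The set is dense in $N$, so (9) holds for all cycles in $N$ by continuity. With $n_i=n(i/k)$, the sum converges to $\oint\Gamma$ as $k\to\infty$. With $n_i=n(1-i/k)$, it converges to $-\oint\Gamma$. ∎

Now let $2\le T<\infty$. Let $n$ generate $\mathcal O_{T-1}$ and let $\pi=(o_{T-2},p_{T-1})$. Markets with the same $\pi$ have the same past and current prices, but may differ in current indices and news. Write $\delta(n)$ and $s(n)$ for indices and shares in period $T-1$. Let $K(\cdot\mid n)$ be the conditional distribution of $y=(\delta_T,p_T)$.

**Assumption 3.**

(a) The outside payoff $u_T((h,0),p^T,\theta^T)$ does not depend on $p_T$.

(b) There is a probability measure $\nu$ such that, for almost all $n$, $K(\cdot\mid n)$ has the same null sets as the product of Lebesgue measure on $\mathbb R^J$ and $\nu$.

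By Theorem 1 and Lemma 2, choices through $T-1$ depend on the market only through $n$. Therefore, $s_T=S(y,n)$ for some function $S$. Define
$$C(y,n)=\int_{-\infty}^0\sum_{j=1}^JS_j(\delta_T+r\mathbf 1,p_T,n)\,dr,$$
where $\mathbf 1$ is a vector of ones. This area under the demand curve will be last-period consumer surplus, as in Small and Rosen (1981). Finally, let
$$A(n,n')=s(n)\cdot\delta(n')\qquad\text{and}\qquad M(n,n')=\int C(y,n)\,K(dy\mid n').$$
Here, $M(n,n')$ is the expected surplus of consumers who have acted as in market $n$ but face the prospects of market $n'$.

**Theorem 3.** Suppose that Assumptions 1–3 hold. Suppose that, for each $\pi$ in a set of positive probability, there is a loop along which $A$ and $M$ are regular and $\oint A\ne0$. Then, for almost all these $\pi$,
$$\oint A+\beta\oint M=0,\tag{10}$$
and $\beta$ is point identified.

*Proof.* We first check that $A$ and $M$ are identified. Theorem 2 identifies $\delta(n)$ and $K$. By Assumption 3(b), it also identifies $S(\cdot,n)$ outside a null set of the product measure. By Fubini's theorem, the same is true of $C(\cdot,n)$. Because $K(\cdot\mid n')$ gives no mass to this null set, $M(n,n')$ is identified for all $n$ and $n'$ in a set of probability one.

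Next, fix $\pi$ and a consumer with private variables $(\theta^{T-1},\varepsilon^{T-1})$. By Lemma 2, her history $h=d^{T-2}$ is the same for all $n$. Suppose that she chooses $j$ in period $T-1$. Her surplus in period $T$ is the excess of her maximal payoff over her outside payoff. It equals the length of the set of $r\le0$ for which she would buy at $(\delta_T+r\mathbf 1,p_T)$. Let $c_j(y)\ge0$ be its expectation over $(\theta_T,\varepsilon_T)$ given $\theta^{T-1}$. If $d(n)$ is her optimal choice in period $T-1$, then Tonelli's theorem shows that $C(y,n)$ is the average of $c_{d(n)}(y)$ over consumers.

By Assumption 1, $K(\cdot\mid n)$ is also the consumer's belief about $y$. So (3) gives her value from choice $j$ as
$$v_j(n)=\delta_j(n)+b_j+\beta\int c_j(y)\,K(dy\mid n).$$
The term $b_j$ is $u_{T-1}$ plus the discounted expected outside payoff in period $T$. By Assumption 3(a), it does not depend on $n$ given $\pi$. Because $d(n)$ is feasible in market $n'$,
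$$V_{T-1}(h;n')-V_{T-1}(h;n)\ge\delta_{d(n)}(n')-\delta_{d(n)}(n)+\beta\int c_{d(n)}(y)\,[K(dy\mid n')-K(dy\mid n)].$$
Average this over consumers, and let $W(n)$ be the average of $V_{T-1}(h;n)$. By (2) and $c_{d(n)}\le\sum_jc_j$, all averages are finite for $n$ and $n'$ in a set of conditional probability one, for almost all $\pi$. We obtain the inequality in Lemma 4 with $\Gamma=A+\beta M$, and hence (10).

Because $\oint A\neq0$, (10) implies that $\oint M\ne0$ and $\beta=-\oint A/\oint M$. Any two observationally equivalent specifications satisfy this at some common $\pi$, so they have the same $\beta$. ∎

The condition $\oint A\ne0$ has a simple interpretation. Take a rectangular loop on which one side changes $\delta_{1,T-1}$ and the other changes news about period $T$, leaving current indices fixed. Then $\oint A$ is the signed area between two current demand curves for product 1, one for each value of the news. It is nonzero if the news shifts current demand in one direction.

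### 3.5 Random coefficients

Theorems 2 and 3 leave the distribution of tastes unrestricted. To predict demand under new price processes, applications impose more structure. In the *random coefficients adoption model*, a consumer buys at most once. Buying $j$ yields $\delta_{jt}+\gamma-\alpha\cdot p_{jt}+\varepsilon_{jt}$, and not buying yields $\varepsilon_{0t}$. The vector $p_{jt}$ holds the price and other characteristics of product $j$. The shocks are independent type-1 extreme value with unknown scale $\psi>0$. The permanent type $(\gamma,\alpha)$ has an unknown distribution $\Phi$ with compact support.

**Corollary 1.** In this model, suppose that the conditions of Theorem 3 hold and that the support of $p_{1T}$ has nonempty interior. Then $\xi$, $\beta$, $\psi$, and $\Phi$ are identified. So are market shares under any specified process of indices, prices, and information.

*Proof.* Theorems 2 and 3 identify $\xi$ and $\beta$. The consumers who have not bought before period $T$ have measure
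$$\mu_n(d\gamma,d\alpha)=q_n(\gamma,\alpha)\,\Phi(d\gamma,d\alpha),$$
where $q_n>0$ is the product of the logit probabilities of waiting in periods $1,\ldots,T-1$.

For almost all $n$, $S(\cdot,n)$ is continuous and thus identified on $\mathbb R^J\times\operatorname{supp}\nu$. Letting $\delta_{jT}\to-\infty$ for $j\ge2$ in $S_1$ identifies
$$L(\delta_1,p_1)=\int\frac{\mu_n(d\gamma,d\alpha)}{1+\exp\{-(\delta_1+\gamma-\alpha\cdot p_1)/\psi\}}.$$
Because $\mu_n$ is nonzero and has compact support, $\delta_1^{-1}\ln L\to1/\psi$ as $\delta_1\to-\infty$. This identifies $\psi$.

The function $L(\cdot,p_1)$ is the convolution of a logistic distribution function with the image of $\mu_n$ under $\alpha\cdot p_1-\gamma$. The logistic characteristic function has no zeros. So the Fourier transform of $\mu_n$ is identified at all multiples of $(-1,p_1)$. By continuity, this holds for all $p_1$ in the support of $p_{1T}$, and hence on an open set. The transform is analytic, so $\mu_n$ is identified.

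Finally, $q_n$ can be computed from (3) using $\beta$, $\psi$, and the identified process of $(\delta_t,p_t,o_t)$. Dividing $\mu_n$ by $q_n$ gives $\Phi$. ∎

### 3.6 Examples

Our first example satisfies all of the assumptions above. It combines aggregate uncertainty, persistent heterogeneity, and persistent demand shocks. Prices are endogenous through both costs and markups.

**Example 1.** Take the adoption model with $2\le T<\infty$, $\beta\le1$, scalar $p_{jt}$, and $0<\alpha\le\bar\alpha$. Let $w_t\in\mathbb R^J$ be an observed cost shifter. In period $t$, a public vector $a_t$ lists $(x_t,w_t)$ and announced forecasts of $(x_\tau,w_\tau)$ for all $\tau>t$. The vector $a_1$ and the later revisions to these forecasts are independent, nondegenerate Gaussian vectors, and the revisions have mean zero. Demand shocks and prices follow
$$\xi_t=\rho\xi_{t-1}+\zeta_t,\qquad p_t=w_t+\omega_t+\phi_t(\delta_t),$$
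with $\xi_0=0$ and $|\rho|\le1$. The vectors $(\zeta_t,\omega_t)$ are nondegenerate Gaussian with mean zero, independent over time, and independent of the announcements. Their components may be correlated. The markup functions $\phi_t$ have Lipschitz constant $\kappa$ in the maximum norm, and
$$\beta|\rho|(1+\bar\alpha\kappa)<1.\tag{11}$$
Consumers know $(a^t,\xi^t,\omega^t)$. The researcher sets $o_t=(a^t,p^t,s^t)$ and $Z_t=a^t$.

The appendix verifies the conditions of Corollary 1. Thus, $\xi$, $\beta$, $\psi$, and $\Phi$ are identified. The researcher does not need to know the pricing rule or the law of motion of $\xi$.

**Example 2.** Suppose that $T$ is finite and consumers have perfect foresight about the market, so that $\mathcal F_t=\mathcal F_1$. Let $o_t$ consist of all the data. Assumption 1 holds trivially and $\mathcal G_t=\sigma(s^T,p^T)$. Theorem 1 says that the path of shares can be inverted for the path of indices, even if purchases at different dates are complements. Theorem 2 then only needs Berry and Haile's conditions for a static market with $JT$ products. Assumption 3(b) fails, because there is no uncertainty about period $T$. The next subsection deals with $\beta$ in this case.

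### 3.7 Extension to other dates and infinite horizons

Theorem 3 uses the terminal period to value changes in the distribution of future prices. We can do without it if we can compare markets with the same price process.

Let $T\le\infty$ and $n=o_1$. The distribution of $(o_2,o_3,\ldots)$ given $n$ can always be generated by a recursion $o_t=g_t(o_{t-1},\eta_t)$, with independent uniform $\eta_2,\eta_3,\ldots$. Under Theorem 2's assumptions, a given recursion yields identified functions $\delta_t(n,\eta)$, $p_t(n,\eta)$, and $s_t(n,\eta)$. Define
$$A_t(n,n')=\mathbb E_\eta[s_t(n,\eta)\cdot\delta_t(n',\eta)].$$

**Theorem 4.** Suppose that Assumptions 1 and 2 hold and that, for some such recursion, all $p_t(n,\eta)$ depend on $n$ only through a function $\pi$ of $n$. Suppose that, for each $\pi$ in a set of positive probability, there is a loop along which all $A_t$ are regular and some $\oint A_t\neq0$. If $T=\infty$, suppose that the $A_t$ on $N\times N$ and their derivatives along the loop are bounded uniformly in $t$. Then, for almost all these $\pi$,
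$$\sum_t\beta^{t-1}\oint A_t=0.\tag{12}$$
The identified set of discount factors has at most $T-1$ points if $T<\infty$, and no limit point in $[0,1)$ if $T=\infty$. It is a single point if, for these $\pi$, the nonzero $\oint A_t$ change sign only once.

*Proof.* For given $n$, consider the market with information $\eta^t$, indices $\delta(n,\cdot)$, and prices $p(n,\cdot)$. By Lemma 2, values in the original model are obtained from (3) using the distribution of $o_{t+1}$ given $o_t$. This is also the distribution of $o_{t+1}$ given $\eta^t$. So, for almost all $n$, this market has shares $s(n,\cdot)$.

Markets with the same $\pi$ have the same information and prices. Therefore, (5) gives the inequality in Lemma 4 with $\Gamma=\sum_t\beta^{t-1}A_t$. The bounds ensure that $\Gamma$ is regular and can be integrated term by term. This gives (12).

Any countable collection of observationally equivalent discount factors solves (12) at some common $\pi$. If $T$ is finite, the left side is a nonzero polynomial of degree at most $T-1$. If $T=\infty$, it is a nonzero power series with bounded coefficients. As in Abbring and Daljord (2020, Theorem 1), it is then analytic on $(-1,1)$, and its zeros have no limit point there. If the coefficients change sign only once, after $t=k$, then the left side divided by $\beta^{k-1}$ is strictly monotone in $\beta>0$ and has at most one zero. ∎

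The restriction on prices holds in two leading cases. The first is Example 2, with $\pi=p^T$. A loop that moves only $\delta_{jt}$ and $\delta_{k,t+1}$ leaves two consecutive terms in (12), and point identifies $\beta$ if they are nonzero. With continuously differentiable demand, shrinking this loop gives
$$\frac{\partial s_{jt}}{\partial\delta_{k,t+1}}=\beta\,\frac{\partial s_{k,t+1}}{\partial\delta_{jt}}.$$
This is a heterogeneous-consumer analogue of the relation between lead and lag coefficients in Becker, Grossman, and Murphy (1994).

In the second case, payoffs are measured in money and price enters only through the index. Then $x_t$ contains minus the price, $p_t$ is empty, and $\pi$ is constant. This is allowed because Assumption 2 does not require $x_t$ to be exogenous. Here, the restriction on prices holds under any conduct and any uncertainty.

## 4 Empirical content

The model restricts the data. In the setting of Theorem 3, almost all values of $\pi$ and all regular loops with $\oint A\ne0$ must give the same positive ratio $-\oint A/\oint M$. Inequality (9) with $\Gamma=A+\beta M$ gives further restrictions. Under Assumptions 1–3, it holds almost surely for cycles of markets drawn independently given $\pi$, with no smoothness. Each such inequality is linear in $\beta$, so these inequalities can also be used when news is discrete.

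Some news is needed. The next result adapts the nonidentification results of Rust (1994) and Magnac and Thesmar (2002) to our setting.

**Theorem 5.** Suppose that $T<\infty$ and that, for all $t$, the distribution of $(\delta_{t+1},p_{t+1})$ given $\mathcal F_t$ depends only on $p^t$. Then every $\beta'>0$ is consistent with the data, even if $\delta$ is known.

*Proof.* By backward induction, $Q_t=\mathbb E[V_{t+1}(d^t)\mid\mathcal F_t,\theta^t]$ is a function of $(p^t,\theta^t)$ for each fixed history $d^t$. So $u'_t=u_t+(\beta-\beta')Q_t$ is an admissible payoff function, with $u'_T=u_T$. A second backward induction in (3) shows that $(u',\beta')$ and $(u,\beta)$ give the same values, and hence the same shares. ∎

Serial correlation in prices is therefore not enough when payoffs depend freely on prices. Something other than the price history must predict future payoffs.

## 5 Practical considerations

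Lemma 1 suggests a way to compute the inversion. For given preferences, an index process that generates $s$ is the unique minimizer of the convex function $W(\delta)-\langle s,\delta\rangle$. With perfect foresight and a finite horizon, this is an unconstrained problem in $JT$ variables. Under uncertainty, it matches shares in all states that consumers consider possible, including those that a given market never reaches.

The results also bear on the choice of instruments. Current cost and demand shifters play their usual role, but forecasts must be instrumented too. Announced subsidies, taxes, and input prices are natural candidates. The same variables can supply the news that identifies $\beta$.

Our conditions are sufficient, and they leave several cases open. We do not cover heterogeneous discount factors, beliefs restricted by inclusive value sufficiency, or identification when consumers have news that the data do not reveal. The index must accrue when a choice is made. If it accrues for as long as a replaceable good is held, as in Gowrisankaran and Rysman (2012), then $d_t$ must denote the good held and $s_t$ must be observed holdings. Finally, if the horizon is infinite and risky prices enter outside the index and respond to news, we identify the demand shocks but make no claim about $\beta$.

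## Appendix: Verification of Example 1

*Assumption 1.* We show by induction that $\mathcal O_t=\mathcal F_t$. Suppose that this holds at $t-1$. Then the measure of remaining consumers is a function of $o_{t-1}$. Fix $(o_{t-1},a_t,p_t)$ and compare two values of $\xi_t$ that differ by $\Delta\ne0$.

Along each path of future innovations, $\delta_\tau$ changes by $\rho^{\tau-t}\Delta$, and $p_\tau$ changes by at most $\kappa|\rho|^{\tau-t}\|\Delta\|$. The value of waiting is a maximum over plans adapted to these innovations and private shocks. Each plan involves at most one purchase, at least one period later. So this value changes by at most $\beta|\rho|(1+\bar\alpha\kappa)\|\Delta\|$, which is less than $\|\Delta\|$ by (11).

Interchanging the two values of $\xi_t$ if needed, take $j$ with $\Delta_j=\|\Delta\|$. For every type, product $j$ gains weakly against all other products and strictly against waiting. So $s_{jt}$ strictly increases. The map from $(o_{t-1},a_t,p_t,\xi_t)$ to $(o_{t-1},a_t,p_t,s_t)$ is therefore a Borel injection, and has a Borel inverse. Hence, $\xi_t$ is $\mathcal O_t$-measurable, and so is $\omega_t=p_t-w_t-\phi_t(\delta_t)$.

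*Assumption 2.* Part (a) follows from independence. For part (b), let $e_t$ list $\mathbb E[(\xi_\tau,\omega_\tau)\mid\mathcal F_t]$ for $\tau\ge t$. Then $m_t=a_t+e_t$ lists the current and forecast values of $(\delta_\tau,w_\tau+\omega_\tau)$. Its next revision is independent of $\mathcal F_t$, and $(\delta_t,p_t)$ is a function of its first block. Moreover, $a^t$ has a density and $e^t$ is an independent Gaussian vector with mean zero. Lemma 3 applies.

*Assumption 3.* Part (a) holds by construction. Take $n=(\pi,a_{T-1},\delta_{T-1})$, which generates $\mathcal O_{T-1}$. Given $n$, the vector $(\delta_T,w_T+\omega_T)$ is Gaussian, with a mean that is affine in $n$ and a fixed, nonsingular covariance. The map $(\delta,c)\mapsto(\delta,c+\phi_T(\delta))$ is a bijection that preserves Lebesgue measure. So $K(\cdot\mid n)$ has a positive density, and part (b) holds with $\nu$ standard normal. The same argument shows that $(a_{T-1},\delta_{T-1},p_{T-1})$ has a positive density given $o_{T-2}$. Thus, $(a_{T-1},\delta_{T-1})$ has full support given $\pi$.

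*The loop.* Fix $\pi$. The value of waiting is continuous in $n$, and so are $s(n)$ and $C(y,n)$. Also, $C(y,n)$ is bounded by a constant times $1+\|y\|$, uniformly in $n$. Differentiating the Gaussian density under the integral shows that $M$ and its derivative in $n'$ are jointly continuous. So $A$ and $M$ are regular along any continuously differentiable loop.

Take a rectangle, traversed at a speed that vanishes at its corners. One side changes $x_{1,T-1}$ and $\delta_{1,T-1}$ by the same amount. The other changes the announced forecast of $w_{1T}$. A higher forecast raises $p_{1T}$ along every path and leaves all other payoffs unchanged. It thus strictly lowers every type's value of waiting and strictly raises $s_{1,T-1}$. Up to sign, $\oint A$ is the integral of this increase over $\delta_{1,T-1}$, so it is nonzero.

Finally, $p_{1T}$ has full support. All conditions of Corollary 1 hold.
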